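\documentclass[reqno,oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\DeclareMathOperator{\capa}{cap}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sB}{\mathsf{B}}

\begin{document}

\title[Fekete Points on Arcs and Curves]{Fekete Points on Arcs and Curves\\ --- complete asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any finite union of disjoint smooth Jordan arcs and curves, we determine to all orders in $1/n$ the largest discriminant of $n$ points and the Fekete points which attain it. Asymptotics through the constant term were known for a single closed curve, by work of Pommerenke, and for a segment. Our constant term is explicit. For a disconnected set it generally oscillates, because the numbers of points on the components solve a closest vector problem. We also prove that a smooth arc has exactly one Fekete set for every large $n$.
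\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper has two goals. The first is to find the asymptotic expansion of the discriminant
\begin{equation}
\Delta_n(K):=\max_{z_1,\dots,z_n\in K}\ \prod_{i\neq k}|z_i-z_k|
\end{equation}
when $K\subset\bC$ is a finite union of smooth arcs and closed curves. The second is to describe the maximising configurations, called \emph{Fekete sets}: how many points go to each component, where each point lies, and whether the configuration is unique.

The problem goes back to Schur \cite{Sch18} and Fekete \cite{Fek23}. The leading order is the classical theorem that $\Delta_n(K)^{1/n(n-1)}$ tends to the logarithmic capacity, while the Fekete points distribute themselves according to the equilibrium measure \cite{ST97}. The circle and the segment are exactly solvable, and Brauchart \cite{Bra24} derived the complete expansion for the segment from its closed formula. For one analytic closed curve, Pommerenke \cite{Pom67,Pom69} found the constant term of $\log\Delta_n$ and the first correction to the positions of the points; see \cite{KK83} for curves of finite smoothness. At the same period Widom \cite{Wid69} studied Chebyshev and orthogonal polynomials on arbitrary systems of arcs and curves. To our knowledge, the Fekete problem for such systems has remained open beyond the leading terms, even for one general arc or for two real intervals. For the related problem on the real line with an external field, Sandier and Serfaty \cite{SS15} determined the minimal energy up to $o(n)$.

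Much more is known at positive temperature, where the maximum is replaced by the integral of $\prod_{i<k}|z_i-z_k|^\beta$. Complete expansions on the real line are proved in \cite{BG13,BG24,BGK15}. The free energy is known through its constant term on a closed curve \cite{WZ22,CJ25,JW26}, and Courteaut, Johansson and Viklund \cite{CJV25} treated a single arc. They call one part of their constant the Fekete energy, in view of its relation to the zero-temperature limit. These results, however, let $n\to\infty$ with $\beta$ fixed, whereas the Fekete problem takes $\beta\to\infty$ first.

We work directly at zero temperature. The condition that the points are in equilibrium is then a closed quadratic equation for their counting measure, a \emph{loop equation}, and it can be solved recursively. For hyperelliptic curves, such a closed recursion for the one-point function is the $\mathcal{Q}$-top recursion of Osuga \cite[Section 4]{Osu23}, building on \cite{CE06}; Definition \ref{def:rec} is its analogue in our setting. We also borrow several tools from the positive-temperature theory. The equilibrium parametrisation and its Grunsky-type kernel are from \cite{CJV25,JW26}. Improving a rough estimate by means of the loop equation, and then interpolating the interaction, is the method of \cite{BG13,BGK15}. The change of variables in Section \ref{sec:points} is a deterministic version of the transport maps of \cite{Shc14,BFG15}.

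Section \ref{sec:def} introduces the geometric data, the loop equation and the recursion. In Section \ref{sec:prop} we prove that the recursion describes the true minimisers, and we deduce the expansion of $\Delta_n(K)$. Section \ref{sec:points} locates the individual points and proves uniqueness. The evaluation of constants is collected in Appendix \ref{sec:app}.

\subsection{Summary of Results}

Let $K=K_1\cup\dots\cup K_m$ be a smooth system of arcs and curves (Definition \ref{def:system}), of which $p$ are arcs. Let $\mu=\rho\,|dz|$ be its equilibrium measure, and put $\omega_j=\mu(K_j)$. In Definition \ref{def:data} we attach three explicit objects to $K$: a constant $C(K)$, a vector $b\in\bR^m$, and the quadratic form $Q(u)$ which gives the electrostatic energy of the conductors $K_j$ carrying charges $u_j$ of sum zero.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro1}
Put
\begin{equation}\label{Theta}
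\Theta_n:=\min\Big\{Q(N-n\omega-b)\ :\ N\in\bZ^m,\ \sum_jN_j=n\Big\}.
\end{equation}
\begin{itemize}
\item[{\bf (A):}] As $n\to\infty$,
\begin{multline}\label{intro}
\log\Delta_n(K)=n^2\log\capa K+n\log n+n\int\log(2\pi\rho)\,d\mu\\
+\frac p4\log n+C(K)-\Theta_n+O(n^{-1}),
\end{multline}
and the expansion continues to every order in $1/n$.
\item[{\bf (B):}] The numbers of Fekete points on $K_1,\dots,K_m$ form a vector $N$ which attains the minimum in \eqref{Theta} up to $O(n^{-1})$.
\end{itemize}
\end{thm}

For a single arc, $\Theta_n=0$ and the expansion is an ordinary asymptotic series. If some $\omega_j$ is irrational, then $\Theta_n$ has no limit (Corollary \ref{cor:osc}). For two real intervals, part (B) says that the number of points in $K_1$ is, apart from near ties, the integer closest to
\begin{equation}\label{two}
\big(n-\tfrac12\big)\,\omega_1+\tfrac12\,\mu_c(K_2).
\end{equation}
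Here $\mu_c$ is the harmonic measure seen from the critical point $c$ of the Green function.

\begin{thm}[Theorem \ref{thm:points} and Theorem \ref{thm:unique}]\label{thm:intro2}
Let $n$ be large.
\begin{itemize}
\item[{\bf (A):}] All endpoints of the arcs are Fekete points. To every order in $1/n$, the Fekete points are the images of Legendre--Lobatto nodes (on arcs) and of equally spaced points (on curves) under a recursively computable parametrisation of $K$.
\item[{\bf (B):}] A Fekete set is determined by its vector $N$ together with one point on each closed curve. In particular, a smooth arc has exactly one Fekete set of $n$ points.
\end{itemize}
\end{thm}

\subsection{Several Future Directions}
\begin{itemize}
\item We assume $C^\infty$ regularity throughout. We do not know the weakest assumption under which \eqref{intro} holds with error $o(1)$. At $\beta=2$, corners are known to produce further logarithmic terms \cite{JV23}.
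\item The rotation of the equally spaced points on a closed curve is invisible to every order in $1/n$, and we do not determine it.
\item An external field may push the equilibrium measure off a part of $K$. The resulting soft edges would need different model configurations, and we do not treat them.
\end{itemize}

\section{Definitions}\label{sec:def}

In this section we transfer the problem to a union of segments and circles, on which the interaction is a smooth perturbation of the exactly solvable one. We then derive the loop equation.

\subsection{Smooth Systems}

\begin{defin}\label{def:system}
A \emph{smooth system} is a union $K=K_1\cup\dots\cup K_m\subset\bC$ of pairwise disjoint sets, none enclosed by another. Each $K_j$ is the image of a $C^\infty$ embedding of a closed interval (an \emph{arc}) or of a circle (a \emph{curve}). We write $p$ for the number of arcs, $\cE$ for the set of their $2p$ endpoints, and $\Omega$ for the unbounded component of $\bC\setminus K$.
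\end{defin}

By the maximum principle, adding points inside the curves changes neither $\Delta_n$ nor the Fekete sets. The condition on enclosure is therefore no loss of generality.

For a compactly supported signed measure $\nu$ whose total variation has finite energy, put $U^\nu(z)=-\int\log|z-w|\,d\nu(w)$ and $I(\nu)=\int U^\nu d\nu$. We use three standard facts \cite{Lan72,ST97}.
\begin{description}
\item[P1] If $\nu$ has total mass zero, then $I(\nu)=\frac1{2\pi}\iint|\nabla U^\nu|^2$, which is positive unless $\nu=0$. Moreover, $|\int F\,d\nu|^2\leq\frac1{2\pi}I(\nu)\iint|\nabla F|^2$ for every compactly supported Lipschitz function $F$.
\item[P2] The Green function $G=-\log\capa K-U^\mu$ is continuous on $\bC$, positive and harmonic in $\Omega$, and zero elsewhere.
\item[P3] For $z\in K$, the mean of $G$ over the circle $|w-z|=r$ equals $\int_0^r\mu(B(z,s))\,ds/s$.
\end{description}

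\subsubsection{The model}
If $K_j$ is an arc, let $M_j=[-2,2]$, with $x=2\cos\theta$ and $\sigma_j=d\theta/\pi$. If $K_j$ is a curve, let $M_j=\bR/2\pi\bZ$, with $x=\theta$ and $\sigma_j=d\theta/2\pi$. Let $M$ be the disjoint union of the $M_j$, and define
\begin{equation}
\ell(x,y):=\begin{cases}-\log|x-y|&x,y\text{ in the same interval},\\ -\log|e^{ix}-e^{iy}|&x,y\text{ in the same circle},\\ 0&\text{otherwise}.\end{cases}
\end{equation}
We regard measures as linear functionals. For a kernel $T$ we write $T\eta(x)=\eta(T(x,\cdot))$ and $T(\eta,\eta')=(\eta\otimes\eta')(T)$.

A \emph{mode} of frequency $k\geq1$ is the function $\cos k\theta$ on an interval, or $\cos k\theta$ or $\sin k\theta$ on a circle, extended by zero to $M$. For a mode $f$ on $M_j$, the Fourier series of the logarithm gives
\begin{equation}\label{modes}
\ell\sigma_j=0,\qquad \ell(f\sigma_j)=\begin{cases}f/k&\text{on an interval},\\ f/(2k)&\text{on a circle}.\end{cases}
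\end{equation}
A function belongs to $C^\infty(M)$ exactly when its mode coefficients decrease rapidly. The $C^r$ norms $\|\cdot\|_r$ and the polynomially weighted norms of the coefficients define the same topology. On an interval this uses Markov's inequality $\|\cos k\theta\|_r\leq C_rk^{2r}$.

Let $\cS$ be the space of signed measures on $M$ with a $C^\infty$ density with respect to $\sum_j\sigma_j$. For $u\in\bR^m$, let $\cS_u$ consist of those $\eta\in\cS$ with $\eta(M_j)=u_j$ for all $j$.

A \emph{parametrisation} is a map $\gamma:M\to K$ which restricts to a $C^\infty$ embedding of each $M_j$ onto $K_j$. Its difference quotients are smooth and do not vanish. Hence
\begin{equation}
L(x,y):=-\log|\gamma(x)-\gamma(y)|=\ell(x,y)+g(x,y)
\end{equation}
with a symmetric kernel $g\in C^\infty(M\times M)$. We put
\begin{equation}
h(x):=g(x,x)=-\log|\gamma'(x)|,\qquad L_t:=\ell+tg\quad(0\leq t\leq1).
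\end{equation}

\begin{lem}\label{lem:solve}
For $t\in[0,1]$, $u\in\bR^m$ and $f\in C^\infty(M)$, there is exactly one $\eta\in\cS_u$ such that $L_t\eta-f$ is locally constant. Its density is linear in $(f,u)$, and continuous in $t$ with values in $C^\infty(M)$. For each $r$ there are $r'$ and $C$, independent of $t$, such that the density has $C^r$ norm at most $C(\|f\|_{r'}+|u|)$.
\end{lem}
\begin{proof}
Subtracting $\sum_ju_j\sigma_j$ and changing $f$ accordingly, we may assume $u=0$. Let $\eta_a$ run over the measures $(\text{mode})\cdot\sigma_j$, scaled so that $\ell(\eta_a,\eta_b)=\delta_{ab}$. The matrix $\Gamma_{ab}=g(\eta_a,\eta_b)$ decreases rapidly in both frequencies. So $\Gamma$ is a compact self-adjoint operator on square-summable sequences, and it maps them continuously to rapidly decreasing ones. For $\eta=\sum_ac_a\eta_a$, the condition to be solved is
\begin{equation}\label{fredholm}
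(1+t\Gamma)c=\hat f,\qquad \hat f_a:=\eta_a(f).
\end{equation}
For rapidly decreasing $c\neq0$, we have $\langle c,(1+\Gamma)c\rangle=I(\gamma_*\eta)>0$ by \textbf{P1}. Thus $1+\Gamma\geq0$. A vector in its kernel satisfies $c=-\Gamma c$, so it decreases rapidly and must vanish. By compactness, $1+\Gamma\geq\varepsilon$ for some $\varepsilon\in(0,1]$, and hence $1+t\Gamma\geq\varepsilon$ for all $t\in[0,1]$. Therefore \eqref{fredholm} has a unique square-summable solution, which is continuous in $t$ and uniformly bounded. The identity $c=\hat f-t\Gamma c$ gives the remaining claims.
\end{proof}

\subsubsection{The equilibrium parametrisation}

\begin{lem}\label{lem:param}
All $\omega_j=\mu(K_j)$ are positive, and there is a parametrisation with $\gamma_*\sigma=\mu$, where $\sigma:=\sum_j\omega_j\sigma_j$.
\end{lem}
\begin{proof}
Start from any parametrisation. Let $\eta^u\in\cS_u$ be the measure for which $L\eta^u$ is locally constant. By \textbf{P1}, the quadratic form $L(\eta^u,\eta^u)$ is positive definite on the hyperplane $\sum_ju_j=0$. It therefore has a minimum on $\sum_ju_j=1$, and at this minimum $L\eta^u$ is constant on $M$. The measure $\gamma_*\eta^u-\mu$ then has mass zero and constant potential on $K$, so it vanishes by \textbf{P1}. Thus $\mu=\gamma_*(f\sum_j\sigma_j)$ with $f\geq0$ smooth.

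Suppose $f(x_0)=0$, and let $z=\gamma(x_0)$. Then $\mu(B(z,s))=O(s^{3/2})$, whether or not $z$ is an endpoint. By \textbf{P3}, the mean of $G$ over $|w-z|=r$ is $O(r^{3/2})$. On the other hand, $\Omega\cup\{z\}$ contains a small closed sector with vertex $z$ and opening $3\pi/4$. In polar coordinates about its axis, the maximum principle gives $G\geq cr^{4/3}\cos(4\phi/3)$ in the sector, for some $c>0$. As $G\geq0$, the mean is at least $c'r^{4/3}$. This contradiction shows that $f>0$.

Finally, change the angle on $M_j$ by $\theta\mapsto\omega_j^{-1}\int_0^\theta f\,d\theta$. This is a diffeomorphism of $\bR/2\pi\bZ$, and it is odd when $M_j$ is an interval. Since smooth even periodic functions are smooth functions of $\cos\theta$, it induces a diffeomorphism of $M_j$ in both cases. Composing $\gamma$ with its inverse gives the required parametrisation.
\end{proof}

We fix this parametrisation from now on. The density $\rho$ of $\mu$ with respect to arc length satisfies
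\begin{equation}\label{rho}
\rho(\gamma(x))\,|\gamma'(x)|=\frac{\omega_j}{\pi\sqrt{4-x^2}}\ \text{ on an interval},\qquad
\rho(\gamma(x))\,|\gamma'(x)|=\frac{\omega_j}{2\pi}\ \text{ on a circle}.
\end{equation}
We may therefore define, for $e\in\cE$ and $z\in K$,
\begin{gather}
H:=\int\log(2\pi\rho)\,d\mu,\qquad \tau_e:=\lim_{z\to e}2\pi\rho(z)|z-e|^{1/2}>0,\\
W(z):=\log(2\pi\rho(z))+\frac12\sum_{e\in\cE}\log|z-e|,
\end{gather}
and $W\circ\gamma\in C^\infty(M)$.

\begin{defin}\label{def:data}
For $u\in\bR^m$ with $\sum_ju_j=0$, let $\nu_u\in\gamma_*\cS_u$ be the measure whose potential is constant on each $K_j$. Let $\nu_*\in\gamma_*\cS$ be the measure of total mass zero for which $2U^{\nu_*}-W$ is constant on $K$. We set
\begin{equation}
Q(u):=I(\nu_u),\qquad
b_j:=\nu_*(K_j)-\frac p2\,\omega_j+\begin{cases}\frac12&K_j\text{ an arc},\\0&K_j\text{ a curve},\end{cases}
\end{equation}
and, with $A$ the Glaisher--Kinkelin constant,
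\begin{multline}\label{CK}
C(K):=p\Big(3\log A-\frac56\log2\Big)+\frac38\sum_{e\in\cE}\log\tau_e+\frac1{16}\sum_{e\neq e'}\log|e-e'|\\
-\frac p2H-\frac{p^2}4\log\capa K+I(\nu_*).
\end{multline}
The double sum runs over ordered pairs of endpoints.
\end{defin}

The form $Q$ is positive definite by \textbf{P1}, and $\sum_jb_j=0$. To see that $\nu_*$ exists, first make $2U^{\nu}-W$ locally constant by Lemma \ref{lem:solve}. Then equalise the constants by adding some $\nu_u$, which is possible because $Q$ is nondegenerate. By \textbf{P1}, $I(\nu_*)$ is $1/8\pi$ times the Dirichlet integral of the bounded harmonic extension of $W$ to $\bC\setminus K$.

A dilation of $K$ by $s>0$ does not change $Q$, $b$ or $I(\nu_*)$. It changes $C(K)$ by
\[
\Big(-\frac{3p}8+\frac{2p^2-p}8+\frac p2-\frac{p^2}4\Big)\log s=0,
\]
and it adds $n(n-1)\log s$ to both $\log\Delta_n$ and $n^2\log\capa K+nH$. \emph{In all proofs we therefore assume $\capa K=1$.} By \textbf{P2} and \eqref{modes}, we then have
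\begin{equation}\label{gsigma}
\ell\sigma=g\sigma=0.
\end{equation}

\subsection{The Loop Equation}

A \emph{configuration} $\mathbf x$ is a list of $n$ distinct points of $M$. Its \emph{occupation vector} $N$ records the number of points on each component. We write
\begin{equation}
u:=N-n\omega,\qquad \lambda_{\mathbf x}:=\sum_i\delta_{x_i},\qquad \xi:=\lambda_{\mathbf x}-n\sigma,
\end{equation}
so that $\xi(M_j)=u_j$ and $\sum_ju_j=0$. By \eqref{gsigma},
\begin{equation}\label{Et}
E_t(\mathbf x):=\sum_{i\neq k}L_t(x_i,x_k)=E_0(\mathbf x)+t\big(g(\xi,\xi)-\xi(h)-n\sigma(h)\big).
\end{equation}
A \emph{$(t,N)$-minimiser} is a configuration which minimises $E_t$ among those with occupation vector $N$. It exists by lower semicontinuity. We identify Fekete sets, through $\gamma$, with the minimisers of $E_1$ over all $N$.

Let $\cV\subset C^\infty(M)$ be the space of functions vanishing at the endpoints of the intervals. For $v\in\cV$ put
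\begin{equation}
D_vL_t:=v(x)\,\partial_xL_t+v(y)\,\partial_yL_t,\qquad \Xi_tv:=(D_vL_t)\sigma.
\end{equation}
The kernel $D_v\ell$ equals $-\frac{v(x)-v(y)}{x-y}$ on an interval and $-\frac12(v(x)-v(y))\cot\frac{x-y}2$ on a circle. Hence $D_vL_t$ is smooth on $M\times M$, with $C^r$ norm at most $C_r\|v\|_{r+1}$. Its restriction to the diagonal is
\begin{equation}
\psi_v:=-v'+tvh'.
\end{equation}

\begin{lem}\label{lem:master}
For $t\in[0,1]$ and $f\in C^\infty(M)$, there are $v_f\in\cV$, $\eta_f\in\cS_0$ and $c(f)\in\bR^m$ such that
\begin{equation}\label{master}
f=\Xi_tv_f+\sum_jc_j(f)\mathbf 1_{M_j},\qquad \Xi_tv_f=L_t\eta_f,\qquad \sigma(v_f\varphi')=\eta_f(\varphi)
\end{equation}
for all $\varphi\in C^\infty(M)$. They are continuous in $t$. They are also linear and continuous in $f$, uniformly in $t$.
\end{lem}
\begin{proof}
We assign a function $v\in\cV$ to each $\eta\in\cS_0$, mode by mode:
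\begin{align*}
\text{interval:}&\quad \cos k\theta\cdot\sigma\ \mapsto\ \tfrac2k\sin\theta\sin k\theta,\\
\text{circle:}&\quad \cos k\theta\cdot\sigma\ \mapsto\ -\tfrac1k\sin k\theta,\qquad \sin k\theta\cdot\sigma\ \mapsto\ \tfrac1k\cos k\theta.
\end{align*}
This defines a continuous linear map. Integration by parts in $\theta$ gives $\sigma(v\varphi')=\eta(\varphi)$.

We claim that $(D_v\ell)\sigma=\ell\eta$. On a circle, $(D_v\ell)\sigma$ is $\omega_j/2$ times the conjugate function of $v$, and the claim follows from \eqref{modes}. On an interval, write $v=\frac1k(\cos(k-1)\theta-\cos(k+1)\theta)$ and use
\[
\frac1\pi\int_0^\pi\frac{\cos l\theta-\cos l\theta'}{\cos\theta-\cos\theta'}\,d\theta'=\frac{\sin l\theta}{\sin\theta}.
\]
This gives $(D_v\ell)\sigma=\frac{\omega_j}k\cos k\theta=\ell\eta$.

Furthermore, $(D_vg)\sigma=v\cdot(g\sigma)'+g\eta=g\eta$ by \eqref{gsigma}. Hence $\Xi_tv=L_t\eta$. It remains to take for $\eta_f$ the measure given by Lemma \ref{lem:solve} with $u=0$.
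\end{proof}

For a continuous functional $\zeta$ on $C^\infty(M)$, let $\|\zeta\|_{-r}=\sup\{|\zeta(f)|:\|f\|_r\leq1\}$. Define a functional $\xi_0$, a linear map $\sP$ and a symmetric bilinear map $\sB$ by
\begin{gather}
\xi_0(f):=\sum_ju_jc_j(f)+\tfrac12\sigma(\psi_{v_f}),\\
(\sP\zeta)(f):=\tfrac12\zeta(\psi_{v_f}),\qquad \sB(\zeta,\zeta')(f):=-\tfrac12(D_{v_f}L_t)(\zeta,\zeta').
\end{gather}
By Lemma \ref{lem:master}, for each $r$ there are $r'$ and $C$, independent of $t$, with
\begin{equation}\label{bounds}
\|\sP\zeta\|_{-r'}\leq C\|\zeta\|_{-r},\qquad \|\sB(\zeta,\zeta')\|_{-r'}\leq C\|\zeta\|_{-r}\|\zeta'\|_{-r}.
\end{equation}

\begin{prop}[Loop equation]\label{prop:loop}
Every configuration satisfies
\begin{equation}\label{loop}
\xi=\xi_0+\frac1n\big(\sP\xi+\sB(\xi,\xi)\big)+\mathsf r,\qquad \mathsf r(f):=\frac1{2n}\sum_iv_f(x_i)\,\partial_iE_t(\mathbf x).
\end{equation}
For a $(t,N)$-minimiser, $\mathsf r=0$.
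\end{prop}
\begin{proof}
Let $v=v_f$. We have $(D_vL_t)(\sigma,\sigma)=\eta_f(L_t\sigma)=0$, and therefore
\begin{align*}
\sum_iv(x_i)\,\partial_iE_t&=(D_vL_t)(\lambda_{\mathbf x},\lambda_{\mathbf x})-\lambda_{\mathbf x}(\psi_v)\\
&=2n\,\xi(\Xi_tv)+(D_vL_t)(\xi,\xi)-n\sigma(\psi_v)-\xi(\psi_v).
\end{align*}
Since $\xi(\Xi_tv)=\xi(f)-\sum_ju_jc_j(f)$, this is \eqref{loop}. In a minimiser, each $x_i$ either is an endpoint, where $v$ vanishes, or satisfies $\partial_iE_t=0$.
\end{proof}

Solving \eqref{loop} formally in powers of $1/n$ leads to the following recursion.

\begin{defin}\label{def:rec}
The functionals $\xi_k=\xi_k(u,t)$ are given by $\xi_0$ above and
\begin{equation}
\xi_{k+1}:=\sP\xi_k+\sum_{k_1+k_2=k}\sB(\xi_{k_1},\xi_{k_2}).
\end{equation}
\end{defin}

Each $\xi_k$ is a polynomial in $u$ of degree at most $k+1$, whose coefficients are continuous in $t$.

\section{Properties}\label{sec:prop}

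We now show that the formal solution describes the minimisers. For functionals, $\zeta=O(a)$ means that $\|\zeta\|_{-r}\leq Ca$ for some $r$ and $C$ independent of $n$, $N$, $t$ and the choice of minimiser. By \eqref{bounds}, if $\zeta=O(a)$ and $\zeta'=O(a')$, then $\sP\zeta=O(a)$ and $\sB(\zeta,\zeta')=O(aa')$.

\subsection{An a priori estimate}

\begin{lem}\label{lem:apriori}
Every $(t,N)$-minimiser with $n\geq2$ satisfies $\|\xi\|_{-1}\leq C(|u|+\sqrt{n\log n})$. There is a constant $\Lambda$ such that every Fekete set satisfies $|u|\leq\Lambda\sqrt{n\log n}$.
\end{lem}
\begin{proof}
Take any configuration. Let $\lambda^\varepsilon$ be the sum of the uniform probability measures on the circles of radius $\varepsilon=n^{-2}$ about the points $\gamma(x_i)$. Superharmonicity gives $I(\lambda^\varepsilon)\leq E_1+n\log(1/\varepsilon)$. By \eqref{rho}, $\mu(B(z,s))\leq C\sqrt s$, so \textbf{P3} gives $\int G\,d\lambda^\varepsilon\leq Cn\sqrt\varepsilon$. Since $U^\mu=-G$ and $I(\mu)=0$,
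\[
I(\lambda^\varepsilon-n\mu)=I(\lambda^\varepsilon)+2n\int G\,d\lambda^\varepsilon\leq E_1+Cn\log n.
\]
If $\|f\|_1\leq1$, then $f\circ\gamma^{-1}$ extends to a function on $\bC$ with bounded Lipschitz constant and support in a fixed disc. Its integral against $\lambda^\varepsilon-n\mu$ differs from $\xi(f)$ by $O(n\varepsilon)$. Hence \textbf{P1} gives, for some $c>0$,
\begin{equation}\label{coer1}
c\|\xi\|_{-1}^2\leq E_1+Cn\log n.
\end{equation}
The same argument applies to each model component, since $[-2,2]$ and the unit circle have capacity one. It bounds $\lambda_{\mathbf x}|_{M_j}-N_j\sigma_j$, and so
\begin{equation}\label{coer0}
c\|\xi\|_{-1}^2\leq E_0+Cn\log n+C|u|^2.
\end{equation}
A convex combination of \eqref{coer1} and \eqref{coer0} shows that \eqref{coer0} holds with $E_t$ in place of $E_0$.

Now choose the points independently, $N_j$ of them with law $\sigma_j$. By \eqref{modes} and \eqref{gsigma}, the expectation of $E_t$ is
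\[
t\sum_{j,j'}u_ju_{j'}\,g(\sigma_j,\sigma_{j'})-t\sum_jN_j\,g(\sigma_j,\sigma_j)\leq C(|u|^2+n).
\]
This bounds the minimum and proves the first claim. Choosing $N$ with $|u|$ bounded shows that a Fekete set has $E_1\leq Cn$. The second claim follows from \eqref{coer1}, because $|u_j|\leq\|\xi\|_{-1}$.
\end{proof}

We call $N$ \emph{admissible} if $|u|\leq\Lambda\sqrt{n\log n}$, and we write $R:=1+|u|$. From now on $n$ is large.

\subsection{Expansion of the counting measure}

\begin{prop}\label{prop:xi}
For every $q\geq0$, the $(t,N)$-minimisers with admissible $N$ satisfy
\begin{equation}\label{xiexp}
\xi=\sum_{k<q}n^{-k}\xi_k(u,t)+O\big(R^{q+1}n^{-q}\big).
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lem:apriori}, $\xi=O(\sqrt{n\log n})$. Inserting this in the right-hand side of \eqref{loop} gives $\xi=O(R+\log n)$. Inserting the new bound gives $\xi=O(R+(R+\log n)^2/n)=O(R)$, which is the case $q=0$.

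Suppose \eqref{xiexp} holds for $q$. Since $\xi_k=O(R^{k+1})$ and $R\leq n$, Definition \ref{def:rec} gives
\[
\sP\xi+\sB(\xi,\xi)=\sum_{k<q}n^{-k}\xi_{k+1}+O\big(R^{q+2}n^{-q}\big).
\]
Then \eqref{loop} gives \eqref{xiexp} for $q+1$.
\end{proof}

The leading term can be identified. Let
\begin{equation}
\chi:=\frac14\sum_{x\text{ endpoint of }M}\delta_x,\qquad \sigma_{\rm arc}:=\frac12\sum_{K_j\text{ arc}}\sigma_j,\qquad \kappa:=\chi-\sigma_{\rm arc}.
\end{equation}
Note that $\kappa$ has mass zero on every component.

\begin{lem}\label{lem:xi0}
We have $\xi_0(u,t)=\kappa+\eta_t$, where $\eta_t$ is the minimiser on $\cS_u$ of
\begin{equation}
J_t(\eta):=\ell(\eta,\eta)+t\big(g(\kappa+\eta,\kappa+\eta)-(\kappa+\eta)(h)\big).
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:solve}, there is $\eta_t\in\cS_u$ for which $L_t\eta_t+t(g\kappa-h/2)$ is locally constant. For nonzero $\eta\in\cS_0$ we get $J_t(\eta_t+\eta)-J_t(\eta_t)=L_t(\eta,\eta)>0$. So $\eta_t$ is the minimiser.

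Let $v=v_f$. On an interval, $\Xi_0v=\ell\eta_f$ has $\sigma_j$-mean zero. Since $v(\pm2)=0$, its values at $2$ and $-2$ are $\int_{M_j}\frac{v(y)}{2-y}\,d\sigma$ and $-\int_{M_j}\frac{v(y)}{2+y}\,d\sigma$. This interval therefore contributes
\[
\frac12\int_{M_j}\frac{y\,v(y)}{4-y^2}\,d\sigma=-\frac12\int_{M_j}v'\,d\sigma
\]
to $\kappa(\ell\eta_f)$, where we integrated by parts. On a circle, both $\kappa$ and $\int v'\,d\sigma$ vanish. Hence $\kappa(\ell\eta_f)=-\frac12\sigma(v')$, and \eqref{master} gives
\[
(\kappa+\eta_t)(\Xi_tv)=\kappa(\ell\eta_f)+\eta_f(tg\kappa+L_t\eta_t)=-\tfrac12\sigma(v')+\tfrac t2\,\eta_f(h)=\tfrac12\sigma(\psi_v).
\]
As $\kappa+\eta_t$ has masses $u_j$, it agrees with $\xi_0$ on every $f$.
\end{proof}

\subsection{Expansion of the discriminant}

Put
\begin{equation}
S_n:=n^2\log\capa K+n\log n+nH+\frac p4\log n,
\end{equation}
and let $\Delta(N)$ be the largest value of $\prod_{i\neq k}|z_i-z_k|$ when $N_j$ of the points lie on $K_j$.

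\begin{prop}\label{prop:fixed}
There are polynomials $F_k$ of degree at most $k+2$ such that, for every $q\geq1$ and admissible $N$,
\begin{equation}\label{fixed}
\log\Delta(N)=S_n+\sum_{k<q}n^{-k}F_k(u)+O\big(R^{q+2}n^{-q}\big).
\end{equation}
The first one is $F_0(u)=C(K)-Q(u-b)$.
\end{prop}
\begin{proof}
Let $\mathsf e(t)$ be the minimum of $E_t$ with occupation vector $N$, so that $\log\Delta(N)=-\mathsf e(1)$. For fixed $n$, the function $\mathsf e$ is a minimum of affine functions with bounded slopes. It is therefore Lipschitz. Where it is differentiable, its derivative is the slope belonging to any minimiser. By \eqref{Et},
\begin{equation}\label{interp}
\log\Delta(N)=-\mathsf e(0)+n\sigma(h)-\int_0^1\big(g(\xi,\xi)-\xi(h)\big)\,dt,
\end{equation}
where $\xi$ belongs to a $(t,N)$-minimiser. Since $g$ and $h$ are smooth, Proposition \ref{prop:xi} expands the integral in powers of $1/n$, with the degrees and the error stated in \eqref{fixed}.

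Its leading term is $\int_0^1s(t)\,dt$, where $s(t)=g(\xi_0,\xi_0)-\xi_0(h)$ is continuous. By Lemma \ref{lem:xi0},
\[
J_{t'}(\eta_{t'})\leq J_{t'}(\eta_t)=J_t(\eta_t)+(t'-t)s(t)
\]
for all $t,t'$. Exchanging $t$ and $t'$ shows that $s(t)$ is the derivative of $J_t(\eta_t)$. Moreover $J_0(\eta_0)=0$, because $\eta_0=\sum_ju_j\sigma_j$. The leading term is thus $\min_{\cS_u}J_1$.

At $t=0$ the components do not interact. So $-\mathsf e(0)$ is the sum of the logarithms of the model discriminants, which are recalled in \eqref{modelexp}. Let $\alpha$ be the locally constant function with value $\alpha_j=\log(2\omega_j)$ on an interval and $\alpha_j=\log\omega_j$ on a circle. Substituting $N_j=n\omega_j+u_j$ in \eqref{modelexp} and expanding in $u/n$ gives
\[
-\mathsf e(0)=n\log n+n\sigma(\alpha)+\frac p4\log n+\sum_ju_j\alpha_j+\sum_{K_j\text{ arc}}\Big(\frac14\log\omega_j+c_*\Big)+\cdots.
\]
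The omitted coefficient of $n^{-k}$ is a polynomial in $u$ of degree at most $k+1$, and truncating before $n^{-q}$ leaves an error $O(R^{q+1}n^{-q})$.

By \eqref{rho} and $\int\log(4-x^2)\,d\sigma_j=0$, we have $\sigma(h+\alpha)=H$. This proves \eqref{fixed} with
\begin{equation}\label{F0}
F_0(u)=\sum_{K_j\text{ arc}}\Big(\frac14\log\omega_j+c_*\Big)+\max_{\eta\in\cS_u}\big(\eta(\alpha)-J_1(\eta)\big).
\end{equation}
We evaluate this expression in Appendix \ref{sec:const}.
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a smooth system. There is a constant $D$ such that the following hold as $n\to\infty$.
\begin{enumerate}
\item For every $q\geq1$,
\begin{equation}
\log\Delta_n(K)=S_n+\max_N\ \sum_{k<q}n^{-k}F_k(N-n\omega)+O(n^{-q}),
\end{equation}
where the maximum is over $N\in\bZ^m$ with $\sum_jN_j=n$ and $|N-n\omega|\leq D$. In particular, \eqref{intro} holds.
\item Every Fekete set satisfies $|u|\leq D$ and $Q(u-b)=\Theta_n+O(n^{-1})$.
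\item For $f\in C^\infty(\bC)$, the Fekete points satisfy
\begin{equation}
\sum_if(z_i)=\Big(n-\frac p2\Big)\int f\,d\mu+\frac14\sum_{e\in\cE}f(e)+\int f\,d(\nu_*+\nu_{u-b})+O(n^{-1}),
\end{equation}
and the later terms of the expansion are $n^{-k}\xi_k(u,1)(f\circ\gamma)$.
\end{enumerate}
\end{thm}
\begin{proof}
Applying \eqref{fixed} to some $N$ with $|u|$ bounded gives $\log\Delta_n\geq S_n-C$. The occupation vector of a Fekete set is admissible by Lemma \ref{lem:apriori}. For this vector, \eqref{fixed} with $q=1$ gives
\[
Q(u-b)\leq C+CR^3/n\leq C+CR^2\sqrt{\log n/n}.
\]
Since $Q$ is positive definite, $|u|$ is bounded. Choose $D$ larger than this bound, and large enough to include the minimisers in \eqref{Theta} for all $n$. Then $\Delta_n$ is the maximum of $\Delta(N)$ over $|u|\leq D$, and (1) and (2) follow from Proposition \ref{prop:fixed}. Part (3) is Proposition \ref{prop:xi} together with the formula \eqref{xi0explicit} for $\xi_0(u,1)$.
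\end{proof}

\begin{cor}\label{cor:osc}
If some $\omega_j$ is irrational, then $\log\Delta_n(K)-S_n$ is bounded but has no limit.
\end{cor}
\begin{proof}
Let $X$ be the hyperplane $\sum_ju_j=0$, and let $Z=\bZ^m\cap X$. The function $\vartheta(x)=\min_{k\in Z}Q(k-x)$ is continuous on the torus $X/Z$. We have $\Theta_n=\vartheta(n\omega'+b)$, where $\omega'=\omega-(1,0,\dots,0)$.

The limit points of $n\omega'$ in $X/Z$ form a closed subgroup. This subgroup is infinite, so it contains the image of a line. Along any line, $\vartheta$ is locally the minimum of finitely many strictly convex quadratic polynomials, and hence it is not constant.
\end{proof}

\subsubsection{Real intervals}
Let $K$ consist of $m$ real intervals. Then
\[
\rho(x)=\frac1\pi\prod_{k=1}^{m-1}|x-c_k|\prod_{e\in\cE}|x-e|^{-1/2},
\]
where the $c_k$ are the critical points of $G$, one in each gap (see e.g. \cite{Wid69}). Thus $W=\log2+\sum_k\log|x-c_k|$. The harmonic measure $\mu_c$ seen from $c\notin K$ satisfies $U^{\mu_c}(x)=-\log|x-c|+\text{const}$ on $K$. Hence $\nu_*=-\frac12\sum_k(\mu_{c_k}-\mu)$, and
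\begin{equation}
b_j=\frac12\Big(1-\omega_j-\sum_{k=1}^{m-1}\mu_{c_k}(K_j)\Big).
\end{equation}
For $m=2$, the number $n\omega_1+b_1$ is \eqref{two}. By Theorem \ref{thm:main}, $N_1$ is the integer closest to it, unless it lies within $O(n^{-1})$ of a half-integer.

\section{Location and Uniqueness of the Fekete Points}\label{sec:points}

So far we have only tested the points against smooth functions. To locate them individually, we change the parametrisation so that the smooth part of the force almost vanishes, and then use the convexity of $E_0$. Throughout this section $|u|\leq D$.

The $(0,N)$-minimisers are classical \cite{Sch18}, \cite[Section 6.7]{Sze75}. On an interval they are the \emph{Legendre--Lobatto nodes}, that is, the zeros of $(4-x^2)P_{N_j-1}'(x/2)$, where $P_k$ is the Legendre polynomial. On a circle they are any $N_j$ equally spaced points. We call such a configuration a \emph{model configuration}.

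\subsection{Construction}

Let $\Phi$ be an orientation-preserving diffeomorphism of $M$ which maps each component to itself. The parametrisation $\gamma\circ\Phi$ has the smooth kernel
\[
g^\Phi(x,y):=L(\Phi(x),\Phi(y))-\ell(x,y),
\]
whose diagonal we denote by $h^\Phi$. For a configuration $\mathbf y$ define the \emph{field}
\begin{equation}
\varphi^\Phi_{\mathbf y}:=2g^\Phi\lambda_{\mathbf y}-h^\Phi.
\end{equation}
Differentiating $E_1(\Phi(\mathbf y))=E_0(\mathbf y)+g^\Phi(\lambda_{\mathbf y},\lambda_{\mathbf y})-\lambda_{\mathbf y}(h^\Phi)$ gives
\begin{equation}\label{force}
\Phi'(y_i)\,(\partial_iE_1)(\Phi(\mathbf y))=\partial_iE_0(\mathbf y)+(\varphi^\Phi_{\mathbf y})'(y_i).
\end{equation}

\begin{prop}\label{prop:Phi}
There are $v_1,v_2,\ldots\in\cV$, polynomial in $u$, with the following property. For $q\geq1$, let $\Phi=\mathrm{id}+\sum_{k=1}^qn^{-k}v_k$. Then $\|(\varphi^\Phi_{\mathbf y})'\|_r=O(n^{-q})$ for every $r$, uniformly over model configurations $\mathbf y$.
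\end{prop}
\begin{proof}
For small $s$, the map $\Phi_s=\mathrm{id}+\sum_{k\leq q}s^kv_k$ is a diffeomorphism of $M$ fixing the endpoints. The function
\[
\Psi_s:=2g^{\Phi_s}\Big(\sigma+\sum_{k<q}s^{k+1}\xi_k(u,0)\Big)-s\,h^{\Phi_s}
\]
is jointly smooth in $s$ and $x$, and $\Psi_0=0$ by \eqref{gsigma}.

The derivative of $g^\Phi$ at the identity in the direction $v$ is $D_vL$. So for $1\leq k\leq q$, the coefficient of $s^k$ in the Taylor series of $\Psi_s$ has the form $2\,\Xi_1v_k+f_k$. Here $f_k\in C^\infty(M)$ depends polynomially on $u,v_1,\dots,v_{k-1}$, and does not depend on $q$. We define $v_k:=-\frac12v_{f_k}$ recursively, using Lemma \ref{lem:master} with $t=1$. Then each of these coefficients is locally constant, and $\|\partial_x\Psi_s\|_r=O(s^{q+1})$.

By Proposition \ref{prop:xi} with $t=0$, we have $\varphi^\Phi_{\mathbf y}=n\Psi_{1/n}+O(n^{-q})$ in every $C^r$. The claim follows.
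\end{proof}

\subsection{Location}

\begin{lem}\label{lem:ends}
For large $n$, every Fekete set contains $\cE$.
\end{lem}
\begin{proof}
Since $\xi=O(1)$, the field $\varphi^{\rm id}_{\mathbf x}=2g\xi-h$ is bounded in $C^1$. The largest point $x_i$ on an interval $M_j$ has
\[
\partial_iE_0=-2\sum_{x_k\in M_j,\ k\neq i}\frac1{x_i-x_k}\leq-\frac{N_j-1}2.
\]
By \eqref{force}, $\partial_iE_1<0$, which forces $x_i=2$. The smallest point is treated in the same way.
\end{proof}

Call a configuration \emph{$\varphi$-critical} if it contains all endpoints of $M$, and $\partial_iE_0+\varphi'(x_i)=0$ at all its other points. On each component we label the points in increasing order. On a circle this means choosing a first point and lifts with $x_1<\dots<x_{N_j}<x_1+2\pi$.

\begin{lem}\label{lem:rigid}
Let $\mathbf x$ be $\varphi$-critical and $\tilde{\mathbf x}$ be $\tilde\varphi$-critical. Suppose that they have the same occupation vector and the same first point on each component. Then
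\[
\max_i|x_i-\tilde x_i|\leq16\max_i|\varphi'(x_i)-\tilde\varphi'(\tilde x_i)|.
\]
\end{lem}
\begin{proof}
Work on one component $M_j$. Put $d_i=x_i-\tilde x_i$ and $d=\max_i|d_i|$, and assume $d>0$. The contribution of this component to $E_0$ is $2\sum_{i<k}l(x_k-x_i)$. Here $l(s)=-\log s$ on $(0,4]$, or $l(s)=-\log(2\sin\frac s2)$ on $(0,2\pi)$. In both cases $l''\geq1/16$. Since $d_i=0$ at the endpoints,
\[
\frac18\sum_{i<k}(d_i-d_k)^2\leq\sum_id_i\big(\partial_iE_0(\mathbf x)-\partial_iE_0(\tilde{\mathbf x})\big)\leq N_j\,d\,\max_i|\varphi'(x_i)-\tilde\varphi'(\tilde x_i)|.
\]
We have $d_1=0$ and $|d_a|=d$ for some $a$. Every other index $i$ satisfies $(d_i-d_1)^2+(d_i-d_a)^2\geq d^2/2$. Hence $\sum_{i<k}(d_i-d_k)^2\geq N_jd^2/2$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:points}
Let $q\geq1$. For every Fekete set of $n$ points of a smooth system, there is a model configuration $\mathbf y$ with the same occupation vector such that, uniformly in $i$,
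\begin{equation}
\gamma^{-1}(z_i)=y_i+\sum_{1\leq k<q}n^{-k}v_k(y_i)+O(n^{-q}).
\end{equation}
\end{thm}
\begin{proof}
Let $\mathbf x$ be the Fekete set, let $\Phi$ be as in Proposition \ref{prop:Phi}, and put $\mathbf w=\Phi^{-1}(\mathbf x)$. Choose the model configuration $\mathbf y$ which has the same first point as $\mathbf w$ on each circle.

We first compare counting measures. Let $\tilde\xi=\lambda_{\Phi(\mathbf y)}-n\sigma$. Since $\Phi=\mathrm{id}+O(n^{-1})$ in every $C^r$,
\[
\tilde\xi=\Phi_*(\lambda_{\mathbf y}-n\sigma)+n(\Phi_*\sigma-\sigma)=O(1).
\]
By \eqref{force} and Proposition \ref{prop:Phi}, we have $(\partial_iE_1)(\Phi(\mathbf y))=O(n^{-q})$ except at the endpoints, where every $v_f$ vanishes. So $\tilde\xi$ satisfies \eqref{loop} with $t=1$ and $\mathsf r=O(n^{-q})$. The induction in the proof of Proposition \ref{prop:xi} then gives $\tilde\xi=\sum_{k<q}n^{-k}\xi_k(u,1)+O(n^{-q})$. Thus $\xi-\tilde\xi=O(n^{-q})$, and pulling back by $\Phi$ gives $\lambda_{\mathbf w}-\lambda_{\mathbf y}=O(n^{-q})$.

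The kernels $g^\Phi$ are bounded in every $C^r$. Hence
\begin{equation}\label{smallfield}
(\varphi^\Phi_{\mathbf w})'=(\varphi^\Phi_{\mathbf y})'+2\big(g^\Phi(\lambda_{\mathbf w}-\lambda_{\mathbf y})\big)'=O(n^{-q})\quad\text{in every }C^r.
\end{equation}
By Lemma \ref{lem:ends} and \eqref{force}, $\mathbf w$ is $\varphi^\Phi_{\mathbf w}$-critical, while $\mathbf y$ is $0$-critical. Lemma \ref{lem:rigid} gives $w_i=y_i+O(n^{-q})$, and it remains to apply $\Phi$.
\end{proof}

\begin{cor}
Fix $e\in\cE$ and $i\geq1$, and let $j_{1,i}$ be the $i$-th positive zero of the Bessel function of order one. The $i$-th Fekete point after $e$ along its arc lies at distance
\[
\Big(\frac{j_{1,i}}{\tau_e\,n}\Big)^2(1+o(1))
\]
from $e$.
\end{cor}
\begin{proof}
The interior Legendre--Lobatto nodes are the zeros of the Jacobi polynomial $P^{(1,1)}_{N_j-2}(x/2)$. By \cite[Theorem 8.1.2]{Sze75}, the $i$-th of them lies at distance $(j_{1,i}/N_j)^2(1+o(1))$ from the endpoint. By \eqref{he}, $|\gamma'|=(\omega_j/\tau_e)^2$ there. Now use Theorem \ref{thm:points} with $q=3$, recalling that each $v_k$ vanishes at the endpoint.
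\end{proof}

\subsection{Uniqueness}

\begin{thm}\label{thm:unique}
Let $n$ be large. If two Fekete sets of a smooth system have the same occupation vector, and have a common point on each closed curve, then they coincide.
\end{thm}
\begin{proof}
Let $\mathbf x,\tilde{\mathbf x}$ be the two sets, labelled on each circle from a common point. Take $\Phi$ from Proposition \ref{prop:Phi} with $q=1$, and put
\[
\mathbf w=\Phi^{-1}(\mathbf x),\qquad \tilde{\mathbf w}=\Phi^{-1}(\tilde{\mathbf x}),\qquad d=\max_i|w_i-\tilde w_i|.
\]
The difference $\zeta=\lambda_{\mathbf x}-\lambda_{\tilde{\mathbf x}}=\xi-\tilde\xi$ satisfies $\|\zeta\|_{-1}\leq Cnd$. Subtracting the two loop equations gives
\[
\zeta=\frac1n\big(\sP\zeta+\sB(\xi+\tilde\xi,\zeta)\big).
\]
Since $\xi+\tilde\xi=O(1)$, the bounds \eqref{bounds} show that for each $r$ there is $r'$ with $\|\zeta\|_{-r'}\leq Cn^{-1}\|\zeta\|_{-r}$. Using this twice, we obtain $\zeta=O(d/n)$. Therefore
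\[
\|\varphi^\Phi_{\mathbf w}-\varphi^\Phi_{\tilde{\mathbf w}}\|_1=2\,\|g^\Phi(\Phi^{-1})_*\zeta\|_1\leq Cd/n.
\]
By \eqref{smallfield}, the second derivative of $\varphi^\Phi_{\mathbf w}$ is $O(n^{-1})$. Together these give
\[
\max_i\big|(\varphi^\Phi_{\mathbf w})'(w_i)-(\varphi^\Phi_{\tilde{\mathbf w}})'(\tilde w_i)\big|\leq Cd/n.
\]
Lemma \ref{lem:rigid} now yields $d\leq Cd/n$, so $d=0$ for large $n$.
\end{proof}

\appendix
\section{Computational Details}\label{sec:app}

\subsection{The model discriminants}

The unit circle has discriminant $n^n$. For the segment, the discriminant formula for Jacobi polynomials \cite[Section 6.71]{Sze75} gives (see \cite{Bra24})
\[
\Delta_n([-2,2])=4^{n(n-1)}\,n^n\,\frac{\mathsf H(n-1)^4}{(n-1)^{n-1}\,\mathsf H(2n-2)},\qquad \mathsf H(k):=\prod_{l=1}^kl^l.
\]
By the Euler--Maclaurin formula, $\log\mathsf H(k)$ equals $(\frac{k^2}2+\frac k2+\frac1{12})\log k-\frac{k^2}4+\log A$ plus an asymptotic series in $k^{-2}$ without constant term. Hence there are constants $a_k$ such that
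\begin{equation}\label{modelexp}
\begin{gathered}
\log\Delta_n(\{|z|=1\})=n\log n,\\
\log\Delta_n([-2,2])\sim n\log(2n)+\frac14\log n+c_*+\sum_{k\geq1}\frac{a_k}{n^k},\qquad c_*:=3\log A-\frac{13}{12}\log2.
\end{gathered}
\end{equation}

\subsection{The constant term}\label{sec:const}

We evaluate \eqref{F0}, identifying $M$ with $K$ through $\gamma$. First,
\begin{equation}\label{Wid}
W=h+\alpha-2g\chi.
\end{equation}
Indeed, on an interval \eqref{rho} gives $h+\alpha=\log(2\pi\rho)+\frac12\log(4-x^2)$, while
\[
-2g\chi=-2L\chi+2\ell\chi=\frac12\sum_{e\in\cE}\log|z-e|-\frac12\log(4-x^2).
\]
On a circle the same two formulae hold without the terms $\log(4-x^2)$. Next, letting $x$ tend to an endpoint $e\in K_j$ in \eqref{rho} gives $\tau_e|\gamma'|^{1/2}=\omega_j$, that is,
\begin{equation}\label{he}
h(e)=2\log(\tau_e/\omega_j).
\end{equation}

Substitute $\eta=\tilde\eta+\sigma_{\rm arc}$ in \eqref{F0}. Then $\kappa+\eta=\chi+\tilde\eta$ and $\ell(\eta,\eta)=\ell(\tilde\eta,\tilde\eta)$. By \eqref{Wid},
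\begin{equation}\label{split}
\eta(\alpha)-J_1(\eta)=\big[\tilde\eta(W)-I(\tilde\eta)\big]+\big[\sigma_{\rm arc}(\alpha)+\chi(h)-g(\chi,\chi)\big].
\end{equation}

We begin with the second bracket. For distinct endpoints, $g(e,e')=-\log|e-e'|$, with an additional $\log4$ if they belong to the same arc. So the bracket equals
\[
\frac12\sum_{K_j\text{ arc}}\log(2\omega_j)+\frac3{16}\sum_{e\in\cE}h(e)+\frac1{16}\sum_{e\neq e'}\log|e-e'|-\frac p4\log2.
\]
Insert \eqref{he} and add the first sum in \eqref{F0}. The coefficient of each $\log\omega_j$ becomes $\frac12-\frac34+\frac14=0$, and the total is
\begin{equation}\label{part1}
p\Big(c_*+\frac14\log2\Big)+\frac38\sum_{e\in\cE}\log\tau_e+\frac1{16}\sum_{e\neq e'}\log|e-e'|.
\end{equation}

For the first bracket of \eqref{split}, write $\tilde\eta=-\frac p2\mu+\nu_*+\nu$. By the definition of $b$, the condition $\eta\in\cS_u$ becomes $\nu\in\cS_{u-b}$. Since $\capa K=1$, we have $U^\mu=0$ on $K$ and $\int W\,d\mu=H$. Also $W-2U^{\nu_*}$ is constant on $K$, and $\nu_*+\nu$ has total mass zero. Therefore
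\begin{equation}\label{part2}
\tilde\eta(W)-I(\tilde\eta)=-\frac p2H+I(\nu_*)-I(\nu).
\end{equation}
The potential of $\nu_{u-b}$ is locally constant on $K$, so $I(\nu)=Q(u-b)+I(\nu-\nu_{u-b})$. By \textbf{P1}, the maximum of \eqref{part2} is attained exactly at $\nu=\nu_{u-b}$.

Adding this maximum to \eqref{part1} and comparing with \eqref{CK}, we obtain $F_0(u)=C(K)-Q(u-b)$. By Lemma \ref{lem:xi0}, the maximiser also gives
\begin{equation}\label{xi0explicit}
\xi_0(u,1)=\chi-\frac p2\,\mu+\nu_*+\nu_{u-b}.
\end{equation}

\begin{thebibliography}{BGK15}

\bibitem[BFG15]{BFG15} F. Bekerman, A. Figalli and A. Guionnet, \emph{Transport maps for $\beta$-matrix models and universality}, Commun. Math. Phys. 338 (2015), 589--619.

\bibitem[BG13]{BG13} G. Borot and A. Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models in the one-cut regime}, Commun. Math. Phys. 317 (2013), 447--483.

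\bibitem[BG24]{BG24} G. Borot and A. Guionnet, \emph{Asymptotic expansion of $\beta$ matrix models in the multi-cut regime}, Forum Math. Sigma 12 (2024), e13.

\bibitem[BGK15]{BGK15} G. Borot, A. Guionnet and K. K. Kozlowski, \emph{Large-$N$ asymptotic expansion for mean field models with Coulomb gas interaction}, Int. Math. Res. Not. (2015), 10451--10524.

\bibitem[Bra24]{Bra24} J. S. Brauchart, \emph{Complete minimal logarithmic energy asymptotics for points in a compact interval: a consequence of the discriminant of Jacobi polynomials}, Constr. Approx. 59 (2024).

\bibitem[CE06]{CE06} L. Chekhov and B. Eynard, \emph{Matrix eigenvalue model: Feynman graph technique for all genera}, JHEP 12 (2006), 026.

\bibitem[CJ25]{CJ25} K. Courteaut and K. Johansson, \emph{Partition function for the 2d Coulomb gas on a Jordan curve}, Ann. Fenn. Math. 50 (2025).

\bibitem[CJV25]{CJV25} K. Courteaut, K. Johansson and F. Viklund, \emph{Planar Coulomb gas on a Jordan arc at any temperature}, arXiv:2504.19887.

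\bibitem[Fek23]{Fek23} M. Fekete, \emph{\"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten}, Math. Z. 17 (1923), 228--249.

\bibitem[JV23]{JV23} K. Johansson and F. Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem[JW26]{JW26} K. Johansson and T. Wolfs, \emph{Limit theorems for Coulomb gases on a Jordan curve in an external potential}, arXiv:2609.20675.

\bibitem[KK83]{KK83} J. Korevaar and R. A. Kortram, \emph{Equilibrium distributions of electrons on smooth plane conductors}, Indag. Math. 45 (1983), 203--219.

\bibitem[Lan72]{Lan72} N. S. Landkof, \emph{Foundations of Modern Potential Theory}, Springer, 1972.

\bibitem[Osu23]{Osu23} K. Osuga, \emph{Refined topological recursion revisited --- properties and conjectures}, arXiv preprint, 2023.

\bibitem[Pom67]{Pom67} Ch. Pommerenke, \emph{\"Uber die Verteilung der Fekete-Punkte}, Math. Ann. 168 (1967), 111--127.

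\bibitem[Pom69]{Pom69} Ch. Pommerenke, \emph{\"Uber die Verteilung der Fekete-Punkte II}, Math. Ann. 179 (1969), 212--218.

\bibitem[ST97]{ST97} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem[SS15]{SS15} E. Sandier and S. Serfaty, \emph{1D log gases and the renormalized energy: crystallization at vanishing temperature}, Probab. Theory Relat. Fields 162 (2015), 795--846.

\bibitem[Sch18]{Sch18} I. Schur, \emph{\"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten}, Math. Z. 1 (1918), 377--402.

\bibitem[Shc14]{Shc14} M. Shcherbina, \emph{Change of variables as a method to study general $\beta$-models: bulk universality}, J. Math. Phys. 55 (2014), 043504.

\bibitem[Sze75]{Sze75} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th edition, Amer. Math. Soc., 1975.

\bibitem[Wid69]{Wid69} H. Widom, \emph{Extremal polynomials associated with a system of curves in the complex plane}, Adv. Math. 3 (1969), 127--232.

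\bibitem[WZ22]{WZ22} P. Wiegmann and A. Zabrodin, \emph{Dyson gas on a curved contour}, J. Phys. A 55 (2022), 165202.

\end{thebibliography}

\end{document}
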